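\documentclass[10pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[OT2,T1]{fontenc}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
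\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tp}{top}

\title[The $3$-adic distribution of central $L$-values]{On the $3$-adic distribution of the central $L$-values of cubic twists of $X_0(27)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\pagestyle{plain}

\begin{abstract}
For the cubic twist of $X_0(27)$ by a cube-free product $D$ of $k(D)$ cubic-special primes, Kezuka showed that the algebraic part of the central $L$-value is divisible by $3^{k(D)+1}$. We determine the limiting distribution of the quotient in $\Z_3$: it is that of the squared Pfaffian of a random alternating matrix of an explicit shape. Hence the bound is attained for $56.01\ldots\%$ of these $D$, the $L$-value is almost always non-zero, and the prime-to-$3$ part of the order of the Tate--Shafarevich group is equidistributed among the unit squares modulo every power of $3$. We prove the corresponding theorem for the twists by $D\equiv\pm1\bmod 9$ with no condition on the prime factors.
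\end{abstract}

\maketitle

\section{Introduction}

Let $E=X_0(27)$, with equation $y^2=4x^3-3^3$. It has complex multiplication by the ring of integers of $K=\Q(\omega)$, where $\omega=e^{2\pi i/3}$. For a cube-free integer $D>1$, consider the cubic twist
$$E(D^2):\ y^2=4x^3-3^3D^2,$$
which is a model of $x^3+y^3=D$. With $\Omega$ the least positive real period of $dx/y$ on $E$, put
$$L^{(\mathrm{alg})}(E(D^2),1)=\frac{\sqrt[3]{D}\,L(E(D^2),1)}{\Omega}\in\Q .$$
Let $k(D)$ be the number of distinct primes dividing $D$, and $r(D)$ the number of these which are inert in $K$. We assume throughout that $D\equiv\pm1\bmod 9$. The root number is then $(-1)^{r(D)}$, so we also assume that $r(D)$ is even.

Following Kezuka \cite{Ke1}, call a prime \emph{cubic-special} when it is totally split in $K(E[27])$ and is not totally split in $K(E[27],(1-\omega)^{1/9})$. Her main theorem on cubic twists is that
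\begin{equation}\label{kez}
\ord_3 L^{(\mathrm{alg})}(E(D^2),1)\geqslant k(D)+1
\end{equation}
when $D$ is composed of such primes, and she gives a numerical example of equality. She later proved the bound $k(D)-1$ with no condition on the primes \cite{Ke2}. Since then, Burungale and Flach \cite{BF} have proved the full Birch--Swinnerton-Dyer formula for these curves when the $L$-value is non-zero. These results imply that
$$\cS(D)=L^{(\mathrm{alg})}(E(D^2),1)\cdot\begin{cases}3^{-k(D)-1}&\text{if } r(D)=0,\\ 3^{-k(D)+1}&\text{if } r(D)>0\end{cases}$$
is the square of an integer. They do not say how often $\cS(D)$ is non-zero, how often \eqref{kez} is an equality, or whether $\cS(D)$ obeys further congruences modulo powers of $3$. We answer these questions by finding the whole $3$-adic distribution of $\cS(D)$.

A \emph{Frobenian} set consists of the primes which are unramified in a finite Galois extension $\mathsf M/\Q$ and whose Frobenius lies in a given non-empty union of conjugacy classes. Let $\cP$ be one of the following:
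\begin{enumerate}
\item[(I)] any Frobenian set of primes $\equiv1\bmod 9$, such as the cubic-special primes;
\item[(II)] the set of all primes $\equiv 1\bmod 3$;
\item[(III)] the set of all primes other than $3$.
\end{enumerate}
Let $\cD(X)$ be the set of cube-free $D$ with $1<D\leqslant X$ which are composed of primes of $\cP$, satisfy $D\equiv\pm1\bmod9$, and have $r(D)$ even. Family (II) is the range in which \cite{Ke1} predicted \eqref{kez}.

For $a\geqslant0$ and even $g\geqslant 0$, let $\mathsf N(a,g)$ be Haar-random among the alternating matrices over $\Z_3$ of size $2a+g$ whose upper left $a\times a$ block is divisible by $3$. Let $\mu_{\rm I}$, $\mu_{\rm II}$ and $\mu_{\rm III}$ be the limits of the laws of
$$\Pf(\mathsf N(a,0))^2,\qquad \Pf(\mathsf N(a,2))^2,\qquad \Pf(\mathsf N(0,g))^2$$
as the size tends to infinity. The limits exist and give no mass to $0$ (Lemma \ref{model} of Appendix A). We shall prove:

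\begin{thm*}
Let $\mu$ be $\mu_{\rm I}$, $\mu_{\rm II}$ or $\mu_{\rm III}$, according to the family. For all $j\geqslant1$ and $b\in\Z$,
$$\lim_{X\to\infty}\frac{\#\{D\in\cD(X):\ \cS(D)\equiv b\bmod 3^j\}}{\#\cD(X)}=\mu(b+3^j\Z_3).$$
\end{thm*}

\begin{cor*}
The following hold in each family.
\begin{enumerate}
\item[(i)] For a set of $D$ of relative density one, $L(E(D^2),1)\neq0$, so that $D$ is not a sum of two rational cubes.
\item[(ii)] The relative density of the $D$ with $3\nmid\cS(D)$ is, in the three families respectively,
$$\prod_{i\geqslant1}(1-3^{-i})=0.5601\ldots,\quad \tfrac23\prod_{i\geqslant3}(1-3^{-i})=0.6301\ldots,\quad \prod_{i\geqslant1}(1-3^{1-2i})=0.6390\ldots$$
Every square modulo $3^j$ is the residue of $\cS(D)$ for a positive proportion of $D$.
\item[(iii)] The prime-to-$3$ part of $\#\Sha(E(D^2)/\Q)$ is equidistributed in $1+3\Z_3$, independently of $\ord_3\cS(D)$. In particular, it tends to infinity along a set of relative density one.
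\end{enumerate}
\end{cor*}

The closest earlier result is due to Koymans and Smith \cite{KS}. They found the distribution of the $3$-Selmer rank over all cubic twists, and the constant $0.6390\ldots$ appears in their work. Families (I) and (II) have density zero among those twists and obey different laws. Smith \cite{Sm} developed a method for the distribution of $p^\infty$-Selmer groups in twist families, and alternating matrices were proposed as a model for such groups in \cite{BKLPR}. Our theorem is not only a statement about Selmer groups. The $3^\infty$-Selmer group determines the valuation of the $L$-value, whereas (iii) concerns its remaining $3$-adic digits.

The proof has three steps. In Section 3 we use elliptic units to write the $L$-value as the determinant of a Hermitian matrix, multiplied by units whose dependence on $D$ is controlled. The entries are Fox derivatives of Frobenius elements, as in the analogy between primes and links \cite{Mo}. Their $m$-th digits are made of terms involving at most $m+2$ prime factors of $D$. In Section 4 we show that the terms involving the most primes do not correlate with functions of fewer primes. Here we follow Smith's idea of working in product sets of twists and taking alternating sums over cubes, and we implement it with the box norm of \cite{Go}. In Section 5 we treat the digits of the determinant one at a time. Family (I) needs an extra argument, because the class of $\omega$ lies in the Selmer group of every twist.

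\section{The $3$-part of the Birch--Swinnerton-Dyer Conjecture.}

Write $E_D=E(D^2)$, $\cL(D)=L^{(\mathrm{alg})}(E_D,1)$, $R=\Z_3[\omega]$ and $K_3=\Q_3(\omega)$. Let $n=2k(D)-r(D)$ be the number of primes of $K$ dividing $D$. Complex conjugation is denoted by $\iota$ or by a bar. For $x\in K^\times$ define $\kappa_x:G_K\to\F_3$ by $\sigma\sqrt[3]x=\omega^{\kappa_x(\sigma)}\sqrt[3]x$. We identify $x\in K^\times/K^{\times3}$ with $\kappa_x$, and note that $\kappa_x(\iota\sigma\iota)=-\kappa_{\bar x}(\sigma)$.

The $3$-adic Tate module of $E$ is $R(\rho)$, where $\rho$ takes values in $1+3R$. That of $E_D$ is $R(\theta)$, where $\theta=\rho\chi_D$ and $\chi_D=\omega^{-\kappa_D}$. The product $\theta\bar\theta$ is the cyclotomic character $\cyc$. Choose $\varpi=\pm\sqrt{-3}$ so that $\chi_D\equiv1+\varpi\kappa_D\bmod\varpi^2$. Since $D$ is a cube in $\Q_3$, the character $\chi_D$ is trivial at $\varpi$.

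\begin{lem}\label{bsd}
Suppose that $\cL(D)\neq0$, and let $\cU(D)$ be its prime-to-$3$ part. Then $\cU(D)$ is the prime-to-$3$ part of $\#\Sha(E_D/\Q)$ and lies in $1+3\Z_3$. Moreover
$$2\ord_3\cL(D)=n+\mathrm{length}_R\Sel_{3^\infty}(E_D/K).$$
\end{lem}

\begin{proof}
Over $\Q$ the torsion is trivial. The Tamagawa numbers are $3$ at $3$ and at the split primes dividing $D$, and $1$ elsewhere \cite{ZK}. So \cite[Corollary 2]{BF} gives $\cL(D)=3^{k(D)-r(D)+1}\#\Sha(E_D/\Q)$, and the last factor is a square.

Let $\Omega'$ generate the period lattice of a N\'eron differential of $E_D/K$. By \cite[Theorem 1.1]{BF}, the groups $E_D(K)$ and $\Sha(E_D/K)$ are finite and
$$2\ord_3\frac{L(E_D,1)}{\Omega'}=\ord_3\frac{\#\Sha(E_D/K)\prod_vc_v}{\#E_D(K)^2}.$$
At $\p\mid D$, inertia acts through $\boldsymbol\mu_3$, so $E_D(K_\p)[3^\infty]=E_D(K)[3^\infty]$ has order $3$ and $c_\p=3$. Over $K_3$ a minimal model is $y^2+y=x^3$, whose differential is $\varpi\,dx/y$ up to a unit, in terms of the original model. Its $3$-torsion point $(-1,\omega)$ has singular reduction, so $c_\varpi=3$. These contributions add up to $1+(n+1)-2=n$.
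\end{proof}

The space $K_3^\times/K_3^{\times3}$ has basis $\omega,3,2,w$, where $K_3(\sqrt[3]w)$ is unramified. Conjugation fixes $2$ and $3$ and inverts $\omega$ and $w$. The units $\equiv1\bmod 3$ span $\langle2,w\rangle$. The only non-trivial Hilbert symbols between basis elements are $(\omega,2)$ and $(3,w)$.

\begin{lem}\label{kummer}
The image of $E(K_3)/\varpi$ in $K_3^\times/K_3^{\times3}$ is $\langle\omega,w\rangle$.
\end{lem}

\begin{proof}
The torsor attached to $d$ is $dx^3+d^{-1}y^3+z^3=0$. It has no point when $3\nmid\ord_\varpi d$, and it has the point $(1,1,1)$ when $d=\omega$. The image is its own annihilator and consists of units, so it also contains $w$.
\end{proof}

\section{A Determinant Formula.}

Fix a finite set $S'$ of $h$ primes of $K$, stable under conjugation and not containing $\varpi$, and put $S=S'\cup\{\varpi\}$. In this section $D$ is supported on $S'$. Let $G$ be the Galois group of the maximal pro-$3$ extension of $K$ unramified outside $S$. Put $\Lambda=\Z_3[[G^{\rm ab}]]$, with its tautological $G$-action. Let $\pi_\p\equiv1\bmod3$ generate $\p$. Then $\omega$, $3$ and the $\pi_\p$ with $\p\in S'$ form a basis of $H^1(G,\F_3)$.

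Choose a place above each $v\in S$, and let $G_v$ be the local pro-$3$ Galois group. For $\p\in S'$, it is generated by a Frobenius element $\varphi_\p$ and an inertia element $\tau_\p$ with $\kappa_{\pi_\p}(\tau_\p)=1$, subject to the relator $\varphi_\p\tau_\p\varphi_\p^{-1}\tau_\p^{-\mathrm N\p}$. If $\p\neq\bar\p$, we take conjugate places above $\p$ and $\bar\p$, and $\varphi_{\bar\p}=\iota\varphi_\p\iota$.

To $v=\varpi$ we attach two labels $o$ and $o'$. The group $G_\varpi$ has one relator and generators $\tau_o,\tau_{o'},\varphi_o,\varphi_{o'}$ dual to $\omega,3,2^{\pm1},w^{\pm1}$. With suitable signs, the additive Hilbert symbol at every $v\in S$ is
\begin{equation}\label{hilb}
(x,y)_v=\sum_{i\text{ at }v}\bigl(x(\varphi_i)y(\tau_i)-x(\tau_i)y(\varphi_i)\bigr).
\end{equation}

Let $F$ be the free pro-$3$ group on symbols $x_i$, for $i\in S'\cup\{o,o'\}$. The map $x_i\mapsto\tau_i$ is a minimal presentation of $G$; call its kernel $\cN$. Choose lifts $\lambda_i\in F$ of the $\varphi_i$. Let $r_v\in\cN$ be the relator of $G_v$, written in the $x_i$ and $\lambda_i$. A cocycle on $F$ may be prescribed freely on the generators. The Fox derivative $\partial_j:F\to\Lambda$ is the cocycle with $\partial_j(x_i)=\delta_{ij}$.

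\begin{lem}\label{pres}
(i) There are $\gamma_v\in\Z_3^\times$ such that $\sum_{v\in S}\gamma_vf(r_v)=0$ for every finite abelian $3$-group $A$ and every equivariant homomorphism $f:\cN\to A(1)$. Moreover, a cocycle with values in $A(1)$ on the free group on the generators of $G_v$ vanishes on the relator.

(ii) Fix a prime $*\in S'$. The $r_v$ with $v\neq*$ generate $\cN$ as a closed normal subgroup, and $R\Gamma(\mathcal O_{K,S},\Lambda)$ is represented by
$$\Lambda\xrightarrow{\ \mathbf t\ }\Lambda^{h+2}\xrightarrow{\ \mathbf F\ }\Lambda^h,\qquad \mathbf t=(\tau_j-1)_j,\quad\mathbf F=(\partial_jr_v)_{v\neq*,\,j}.$$
\end{lem}

\begin{proof}
An equivariant homomorphism from the relation group of $G_v$ to $A(1)$ is determined by its value on the relator. Transgression maps these homomorphisms onto $H^2(G_v,A(1))=A$. Hence evaluation and transgression are both bijective, and by naturality they differ by a unit $\gamma_v$. Injectivity of transgression gives the second claim of (i), and the reciprocity law gives the first.

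As $K$ has class number one, $H^2(G,\F_3)$ injects into $\bigoplus_{v\neq*}H^2(G_v,\F_3)$, and it has dimension $h$. So the $r_v$ with $v\ne*$ form a minimal set of relators. Finally, $G$ has cohomological dimension at most $2$ and computes the cohomology of $\mathcal O_{K,S}$ \cite[\S\S8.3, 10.4]{NSW}.
\end{proof}

For $v\mid3D$, let $Z_v$ be the module of cocycles $G_v\to R(\theta)$ whose class lies in the Kummer image. We view it inside $R^2$ or $R^4$ by evaluating on the generators. For $\p\mid D$ it is spanned by $(\theta-1)/\varpi$, so it is the kernel of
$$\row_\p(c)=c(\lambda_\p)-\frac{\theta(\varphi_\p)-1}{\theta(\tau_\p)-1}\,c(x_\p).$$
The module $Z_\varpi$ has rank $2$ and does not depend on $D$. By Lemma \ref{kummer} its reduction modulo $\varpi$ has dimension $2$. It is therefore a direct summand, cut out by two fixed linear forms
$$\row_o(c)\equiv c(\lambda_o),\qquad\row_{o'}(c)\equiv c(x_{o'})\pmod\varpi .$$
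For any cocycle $c:F\to R(\theta)$, a direct computation gives
\begin{equation}\label{rel}
c(r_\p)=(1-\theta(\tau_\p))\row_\p(c)\quad(\p\mid D),\qquad c(r_\q)=(\theta(\varphi_\q)-\mathrm N\q)\,c(x_\q)\quad(\q\nmid D).
\end{equation}
The form $c(r_\varpi)$ vanishes on $Z_\varpi$ and modulo $\varpi$, so it is $\varpi$ times a fixed combination of $\row_o$ and $\row_{o'}$.

\begin{defn}
Fix a prime $*\mid D$, and consider the $n+1$ labels $o$, $o'$ and $\p\mid D$ with $\p\neq*$. Identify $R^{n+1}$ with the cocycles $F\to R(\theta)$ which vanish on the generators with any other label. Let $M(D)$ be the square matrix whose rows are the forms $\row_i$ for these $n+1$ labels.
\end{defn}

\begin{lem}\label{sel}
We have $M(D)c\equiv0\bmod\varpi^m$ if and only if $c\bmod\varpi^m$ is a cocycle on $G$ with class in $\Sel_{\varpi^m}(E_D/K)$. In that case $c\bmod\varpi^{m+1}$ is also a cocycle on $G$. Moreover $\ord_\varpi\det M(D)=\mathrm{length}_R\Sel_{3^\infty}(E_D/K)$.
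\end{lem}

\begin{proof}
If $M(D)c\equiv0\bmod\varpi^m$, then $c(r_v)\equiv0\bmod\varpi^{m+1}$ for $v\neq*$, so $c\bmod\varpi^{m+1}$ descends to $G$. Then \eqref{rel} gives $\row_*(c)\equiv0\bmod\varpi^m$, and all the local conditions hold. The converse is clear. With coefficients $K_3/R$, the coboundaries are the multiples of $(\theta-1)/\varpi$, whose value at $x_*$ is a unit. So the kernel of $M(D)$ on $(K_3/R)^{n+1}$ is the Selmer group.
\end{proof}

We write $\doteq$ for equality up to a sixth root of unity. Split $G^{\rm ab}$ as a finite group times $\Gamma\cong\Z_3^2$. We need the following properties of elliptic units, twisted by $\cyc^{-1}$. The first is part of their construction \cite[15.5]{Ka}. The second is the main conjecture of Johnson-Leung and Kings \cite[Theorem 5.2]{JLK}; enlarging $S$ multiplies its two sides by the same Euler factors. The third is the explicit reciprocity law \cite[Proposition 15.9]{Ka}.

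\begin{fact}\label{zeta}
There is an element $z\in H^1(G,\Lambda)\otimes\mathrm{Frac}(\Lambda)$ with these properties.
\begin{enumerate}
\item $(\sigma-1)z$ comes from $H^1(G,\Lambda)$ for every $\sigma\in G^{\rm ab}$.
\item Let $\eta$ be a character of the torsion subgroup of $G^{\rm ab}$, and $\Lambda_\eta=\Z_3[\eta][[\Gamma]]$. Then $H^2(G,\Lambda_\eta)$ is torsion, and the image of $z$ is a basis of $\det^{-1}R\Gamma(\mathcal O_{K,S},\Lambda_\eta)$.
\item The dual exponential map gives a linear form $\xi$ on $H^1(K_3,R(\rho))\otimes\Q$, independent of $D$, whose kernel is spanned by the Kummer image. The specialisation $z_D$ of $z$ at $\theta$ satisfies
$$\xi(z_D)\doteq D^{-1/3}\cL(D)\prod_{\q\in S',\ \q\nmid D}\Bigl(1-\frac{\theta(\varphi_\q)}{\mathrm N\q}\Bigr),\qquad\text{where } D^{1/3}\in\Z_3.$$
\end{enumerate}
\end{fact}

The point of the next result is that one unit $u$ serves for all $D$.

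\begin{prop}\label{det}
For each $*\in S'$ there are $u\in\Lambda^\times$ and $\gamma\in K_3^\times$ such that, for all $D$ divisible by $*$,
$$\cL(D)\doteq\gamma\,\theta(u)\,D^{1/3}\,\mathrm{rad}(D)^{-2}\,\varpi^{n}\det M(D).$$
\end{prop}

\begin{proof}
Let $\mathbf m\in\bigwedge^2\Lambda^{h+2}$ be the vector of signed maximal minors of $\mathbf F$. Over $\mathrm{Frac}(\Lambda)$, the kernel of $\mathbf F$ is spanned by $\mathbf t$ and a representative of $z$. Hence $\mathbf t\wedge z=u\,\mathbf m$ with $u\in\mathrm{Frac}(\Lambda)$. Fact \ref{zeta}(2) says that the image of $u$ is a unit of every $\Lambda_\eta$. In particular $u\in\Lambda[1/3]$.

Let $\mathfrak Q$ be the kernel of $\Lambda\to\F_3[[\Gamma]]$; it is the only associated prime of $\Lambda/3\Lambda$. Each $\tau_\p$ has finite order in $G^{\rm ab}$, so $\partial_jr_\p\equiv(\varphi_\p-1)\delta_{j\p}\bmod\mathfrak Q$. Each $\varphi_\p$ has infinite order, so these $h$ rows are independent modulo $\mathfrak Q$. They lie in the row span of $\mathbf F$, and hence some coordinate of $\mathbf m$ is a unit of $\Lambda_{\mathfrak Q}$. By Fact \ref{zeta}(1), $z$ is integral at $\mathfrak Q$. Therefore $u\in\Lambda[1/3]\cap\Lambda_{\mathfrak Q}=\Lambda$. Since $\Lambda$ is local, $u$ is a unit.

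Extend $\xi$ to a linear form in the values at the four generators of $G_\varpi$. Specialise $\mathbf t\wedge z=u\,\mathbf m$ at $\theta$, and pair it with the wedge product of $c\mapsto c(x_*)$ and $\xi$. This shows that $(\theta(\tau_*)-1)\xi(z_D)$ is $\pm\theta(u)$ times the determinant of the forms $c(r_v)$, $v\neq*$, and $\xi$, with the column $*$ removed.

The forms $c(r_\varpi)$ and $\xi$ span the same plane over $K_3$ as $\row_o$ and $\row_{o'}$, and the change of basis does not depend on $D$. By \eqref{rel}, each $\q\nmid D$ contributes $-\mathrm N\q$ times its non-zero Euler factor. Each $\p\mid D$ other than $*$ contributes $1-\theta(\tau_\p)\doteq\varpi$. Now apply Fact \ref{zeta}(3).
\end{proof}

Next we make the matrix Hermitian. By \emph{local constants} at $v$ we mean a bounded number of elements of $R$ which depend only on $v$ and on $\chi_D|_{G_v}$.

\begin{prop}\label{herm}
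There is $T(D)\in\mathrm{GL}_{n+1}(R)$ such that $H(D)=T(D)M(D)$ is Hermitian, with the following properties.
\begin{enumerate}
\item[(i)] Modulo $\varpi$, the $i$-th coordinate of $T(D)^*c$ is $c(x_i)$ for $i\neq o'$, and is $c(x_{o'})-c(\lambda_{o'})$ for $i=o'$.
\item[(ii)] The $(j,i)$ entry of $T(D)$ is obtained by fixed ring operations and conjugation from local constants, from $\theta(\partial_j\lambda_o)$ and $\theta(\partial_j\lambda_{o'})$, and from boundedly many numbers $\varpi\theta(\nu)$, where $\nu\in\Lambda$ depends only on $i$, $j$ and $*$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\dagger$ be the involution $\sigma\mapsto\cyc(\sigma)\sigma^{-1}$ of $\Lambda$, so that $\theta(\nu^\dagger)=\overline{\theta(\nu)}$. Let $c,c':F\to\Lambda$ be cocycles. As $F$ is free, there is a unique continuous $b:F\to\Lambda$ which vanishes on the generators and satisfies
$$b(gg')=b(g)+\cyc(g)b(g')+c'(g)^\dagger\,g\,c(g').$$
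Each $b(g)$ is a sesquilinear form in $(c,c')$. Let $\mathcal I$ be the $\Lambda$-module of forms generated by $c(r_v)c'(x_j)^\dagger$ and $c(x_j)c'(r_v)^\dagger$, for $v\neq*$ and all $j$. For $s\in\cN$, the form $c(s)$ is a combination of the $c(r_v)$. Hence
$$b(gs)\equiv b(g)+\cyc(g)b(s),\qquad b(sg)\equiv b(s)+b(g)\pmod{\mathcal I}.$$
So $b|_\cN$ is, modulo $\mathcal I$, a homomorphism equivariant for $\cyc$. Applying Lemma \ref{pres}(i) to finite quotients gives
\begin{equation}\label{recip}
\sum_{v\in S}\gamma_v\,b(r_v)\in\mathcal I .
\end{equation}

Specialise at $\theta$ and take $c,c'\in R^{n+1}$. The terms with $v\nmid3D$ vanish. For $v\mid3D$, the second claim of Lemma \ref{pres}(i) shows that $B_v=\gamma_vb(r_v)$ is a form in the values of $c$ and $c'$ on the local generators alone. Its coefficients are local constants. On cocycles of $G_v$ it is the local Tate pairing, up to a common sign. So $B_v$ vanishes on $Z_v\times Z_v$, and we may assume that it reduces to \eqref{hilb}. Thus
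$$B_v(c,c')=\sum_{i\text{ at }v}\bigl(\row_i(c)\overline{P_i(c')}-Q_i(c)\overline{\row_i(c')}\bigr),$$
where $P_i$ and $Q_i$ are local linear forms. Both reduce to $c(x_i)$ if $i\ne o'$, and to $-c(\lambda_{o'})$ if $i=o'$. We add $\row_{o'}$ to both $P_{o'}$ and $Q_{o'}$, which does not change $B_\varpi$.

Since $c(x_*)=c'(x_*)=0$, the form $B_*$ is a multiple of $\varpi\,c(\lambda_*)\overline{c'(\lambda_*)}$, hence of $c(r_*)\overline{c'(\lambda_*)}$. This is the specialisation of an element of $\mathcal I$. Every $c(r_v)$ is $\varpi$ times a combination of the rows at $v$. So $B_*$ and the right side of \eqref{recip} can be absorbed into the $P_i$ and $Q_i$, changing their coefficients by terms of the last kind in (ii).

We obtain a matrix identity $P^*M=M^*Q$. Taking adjoints gives $Q^*M=M^*P$, so $T=\frac12(P+Q)^*$ has the required properties. It is invertible by (i).
\end{proof}

Let $V_m$ be the reduction modulo $\varpi$ of $\{c:Hc\equiv0\bmod\varpi^m\}$, where $H=H(D)$. Write $x_\p$ also for the coordinate $x(\tau_\p)$ of a class $x$. Then $V_1=\{x\in\Sel_\varpi(E_D/K):x_*=0\}$. If $x,y\in V_m$ have such lifts $c,c'$, put
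$$\langle x,y\rangle_m=\varpi^{-m}c'^*Hc\bmod\varpi .$$
As $H$ is Hermitian, this is a well-defined $(-1)^m$-symmetric form with radical $V_{m+1}$, and
\begin{equation}\label{length}
\ord_\varpi\det H=\sum_{m\geqslant1}\dim V_m .
\end{equation}

\begin{lem}\label{conj}
Suppose that $V_1$ is stable under conjugation. Then so is each $V_m$, and $\langle\bar x,\bar y\rangle_m=(-1)^{m+1}\langle x,y\rangle_m$.
\end{lem}

\begin{proof}
By Lemma \ref{sel}, $c$ is a cocycle on $G$ modulo $\varpi^{m+1}$. Its restriction to $G_v$ is an element of $Z_v$ plus $\varpi^me_v$, with $e_v\in H^1(G_v,\F_3)$. By \eqref{hilb} and Proposition \ref{herm}(i),
$$\langle x,y\rangle_m=\sum_{v\mid 3D}(e_v,y)_v .$$
This is Cassels' formula for his pairing. It is unchanged if a multiple of $(\theta-1)/\varpi$ is added to $c$, and such an addition restores the condition at $*$ when necessary. Now replace $c$ by $\sigma\mapsto\overline{c(\iota\sigma\iota)}$. Conjugation multiplies $\varpi^m$ by $(-1)^m$ and Hilbert symbols by $-1$.
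\end{proof}

Thus $V_m=V_m^+\oplus V_m^-$ under conjugation. For odd $m$ the form consists of alternating forms on $V_m^+$ and on $V_m^-$. For even $m$ it is a pairing between $V_m^+$ and $V_m^-$.

\section{Boxes of Twists.}

Put $\ell=\log\log X$. A quantity is \emph{negligible} if it is $O(\exp(-\ell^A))$ for every $A$. We may suppose that $\mathsf M\supset K$ in family (I), and we take $\mathsf M=K$ in the other two.

Divide the primes among consecutive intervals $(P,P(1+\ell^{-2})]$. An interval, and any prime in it, is \emph{large} if $P>\exp\exp\ell^{1/3}$ and \emph{small} otherwise. A large interval is \emph{middle} if $\log\log P\leqslant\ell-2\sqrt\ell$, and \emph{top} if $\log\log P>\ell-\sqrt\ell$.

\begin{defn}
A box $\cB$ is the set of products $D_0p_1\cdots p_t$ with $p_i\in X_i$. Here $D_0$ is a fixed cube-free product of small primes of $\cP$. Each $X_i$ consists of all the split primes, or all the inert primes, of $\cP$ in a large interval, and these intervals are distinct and increasing. For a small fixed $\delta>0$, the box is regular if:
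\begin{enumerate}
\item $k(D_0)\leqslant\ell^{2/5}$, $t\leqslant2\ell$, and at most $\ell^{2/3}$ indices $i$ are not middle;
\item there are at least $\delta\ell$ split middle indices and at least $\delta\sqrt\ell$ split top indices;
\item in family (III), there are at least $\delta\ell$ inert indices.
\end{enumerate}
\end{defn}

By Lemma \ref{boxes}, it suffices to work in one regular box on which $r(D)$ is even, with errors $o(\#\cB)$ uniform in the box. Let $\cB^\circ$ be the set of $D\equiv\pm1\bmod9$ in it. Let $S'$ consist of all primes dividing an element of $\cB$. Above each split rational prime, one of the two primes of $K$ is labelled first, so the matrices of Section 3 are indexed uniformly over the box. We say that the primes of $K$ dividing $p_i$ lie \emph{above} the index $i$.

Fix an integer $m_0$; implied constants may depend on it. The \emph{type} of a large prime $p$ records $p\bmod3^{m_0+2}$ and, for each $\p\mid p$:
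\begin{itemize}
\item the class of $\pi_\p$ modulo cubes at the places dividing $3D_0$;
\item the values at $\varphi_\p$ of $\kappa_\omega$, $\kappa_3$ and the $\kappa_{\pi_\q}$ with $\q\mid D_0p$;
\item the local constants at $\p$ modulo $\varpi^{m_0+1}$, for each value of $\chi_D(\varphi_\p)$.
\end{itemize}
The \emph{class} of $D$ records the types of the $p_i$ and the cubic residue symbols between primes above distinct indices. There are $\exp(O(\ell^2))$ classes. The class determines $D\bmod 9$ and, given the position of $*$, the matrix $H(D)\bmod\varpi$.

\begin{defn}
A subspace $V\subset V_1$ is spread if it vanishes above some set $I_0$ of $m_0$ middle indices, none of them below $*$, and if any element of $V$ which vanishes above all middle indices, or above all split top indices, is a power of $\omega$. The set $I_0$ is isolated if every $c\in\F_3^{n+1}$ for which $Hc$ is supported above $I_0$ itself vanishes above $I_0$.
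\end{defn}

\begin{prop}\label{redei}
After discarding classes of total size $o(\#\cB)$, one can choose the position of $*$ in each class of $\cB^\circ$ so that the following hold.
\begin{enumerate}
\item[(i)] In families (I) and (II), $V_1$ is stable under conjugation and is spread with $I_0$ isolated, and $\dim V_1^-=\dim V_1^++2$. The limiting law of $\dim V_1^+$ is that of the left nullity of a uniform matrix over $\F_3$ of size $a\times(a+1)$, respectively $a\times(a+2)$, as $a\to\infty$.
\item[(ii)] In family (III), $*$ lies above the index $1$, and $V_1=V_1^+$ has dimension $r(D)-2$. No non-zero element of $V_1$ is constant above the middle indices other than $1$. Given the types, $V_1$ is asymptotically uniform among the subspaces of this dimension in a fixed space $Z^+\subset\F_3^t$ of codimension $O(\ell^{2/5})$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W$ be the span of $\omega$ and the $\pi_\p$ with $\p\mid D$. Put $\beta(x,y)=\sum_{i\neq o'}\row_i(x)y(\tau_i)$, including the term $i=*$. By \eqref{hilb} and reciprocity, $\beta$ is a symmetric form on $W$. Its radical is $\Sel_\varpi(E_D/K)$, and $\beta(\bar x,\bar y)=-\beta(x,y)$. So $\beta$ amounts to a R\'edei matrix. Its columns correspond to the basis of $W^+$ formed by the rational primes dividing $D$. Its rows correspond to the basis of $W^-$ formed by $\omega$ and the $\pi_\p/\pi_{\bar\p}$.

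For split $p$ with first prime $\p$, put $[q,p]=\kappa_q(\varphi_\p)$. The row of a large split $p$ is, up to sign,
$$\sum_{q\mid D,\ q\neq p}[q,p]\,\bigl(x_q-\ord_q(D)\,x_p\bigr).$$
The class of $D$ is in the kernel, and we remove it by deleting the column $p_1$. In family (I) the row $\omega$ is zero, and we delete it too. Call a remaining row or column small unless it belongs to a large prime. The types determine the small rows and columns.

\emph{The large block is uniform.} We claim that, given the types, the symbols $[p_j,p_i]$ with $p_i$ split and $j\neq i$ are independent and uniform, up to a negligible error. Take a non-trivial character of these symbols, and fix all the primes except a pair $p,q$ which it involves. If $q$ is inert, the factor depending on both primes is a power of $(q/\pi_\p)_3$. If both are split, cubic reciprocity gives
$$\omega^{a[q,p]+b[p,q]}=(\pi_\p/\pi_\q)_3^{a+b}\,(\pi_\p/\pi_{\bar\q})_3^{a-b}.$$
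In either case Lemma \ref{sieve} shows that the average is negligible, which proves the claim. The large entries of a large row are an affine bijective function of the symbols $[p_j,p]$. So the block of large rows and large columns is a uniform matrix.

\emph{The small rows and columns have full rank.} A non-trivial combination of small rows, restricted to the large columns, is a cubic Dirichlet character evaluated at the $p_i$. A non-trivial combination of small columns, restricted to the large rows, is $\pm\kappa_d(\varphi_\p)$ for a non-cube $d$ composed of primes dividing $D_0$. Neither of the corresponding cubic extensions lies in $\mathsf M$: each is ramified at a prime of $\cP$, or has conductor $9$ while $\mathsf M=K$. By Lemma \ref{cheb}, such a combination vanishes at a given split top index with probability less than $1/2$. There are $3^{O(\ell^{2/5})}$ combinations and at least $\delta\sqrt\ell$ such indices. So we may assume that none vanishes identically.

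Let $Y$ be the kernel of the small rows, and $Y_0\subset Y$ the subspace supported on the small columns. Let $Z^+\cong Y/Y_0$ be the projection of $Y$ to the large columns. Let $Z^-$ be the space of combinations of large rows which kill $Y_0$. Both have codimension $O(\ell^{2/5})$, and $\beta$ induces a uniform pairing $\Phi$ on $Z^+\times Z^-$. By the previous paragraph, taking large coordinates identifies the two kernels of the reduced R\'edei matrix with those of $\Phi$. Also $\dim Z^--\dim Z^+$ is $1$, $2$ or $2-r(D)$ in the three families. This gives the assertions about dimensions.

In family (III), $\ker\Phi$ is a uniform subspace of $Z^+$ of codimension $\gg\ell$. It almost always meets a given subspace of dimension $O(\ell^{2/3})$ trivially, and (ii) follows.

\emph{Choice of indices in (I) and (II).} After excluding $O(\ell^{2/5})$ indices, the remaining coordinates are linearly independent on both $Z^+$ and $Z^-$. Given its rank $s$, we may write $\Phi=\sum_{j\leqslant s}e_j^\vee\otimes f_j^\vee$ for independent uniform bases $(e_j)$ and $(f_j)$. Take any bounded set of remaining indices. On it, the coordinates of the kernel vectors $e_j,f_j$ $(j>s)$, and the entries $\sum_{j\leqslant s}e_j(i)f_j(i')$ of the partial inverse of $\Phi$, are asymptotically independent and uniform.

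Let this set grow slowly, using both middle and top indices. With probability $1-o(1)$, both kernels then inject into the middle coordinates and into the top coordinates. With the same probability there is a set $I_1$ of $m_0+1$ middle indices on which the kernel vectors and the partial inverse all vanish. It follows that if $x\in W$ and $\beta(x,\cdot)$ is a combination of the coordinates above $I_1$, then $x$ is constant above $I_1$, and its minus part vanishes there. Take $*$ above one index of $I_1$, and let $I_0$ consist of the others. This proves (i).
\end{proof}

We now turn to the higher digits. Regard elements of $\Lambda$ as measures on $G^{\rm ab}$. For $\p\mid D$, a label $j$ and a set $I$ of indices, put
$$\mu(\p,j;I)=\int\prod_{i\in I}\kappa_{p_i}\ d(\partial_j\lambda_\p)\in\F_3 .$$
Let $1\leqslant m\leqslant m_0$, let $I$ be a set of $m$ middle indices, and let $p$ be the prime at a split top index. A \emph{leading term} is a function $g$ on $\cB$ of one of two shapes.
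\begin{enumerate}
\item[(A)] With $q$ the prime at a further middle index,
$$g=\sum_{\p\mid p}\sum_{\q\mid q}C_{\p\q}\,\mu(\p,\q;I),\qquad C\neq0,\quad C_{\bar\p\bar\q}=(-1)^{m+1}C_{\p\q}.$$
\item[(B)] With arbitrary coefficients $d_{\p\rr}\in\F_3$,
$$g=\sum_{\p\mid p}\Bigl(C_\p\,\mu(\p,o;I)+\sum_{i\in I}\sum_{\rr\mid p_i}d_{\p\rr}\,\mu(\p,\rr;I\setminus\{i\})\Bigr),\qquad C\neq0,\quad C_{\bar\p}=(-1)^mC_\p .$$
\end{enumerate}
The coefficients are constant over the box. Let $J$ be the set of indices involved. It has $m+2$ elements in case (A) and $m+1$ in case (B).

\begin{prop}\label{key}
The places, the labelling and the lifts $\lambda_i$ can be chosen so that the following holds. Let $g$ be a leading term. For each $i\in J$, let $f_i$ be a function on $\cB$ which is bounded by $1$ and independent of $p_i$. Then the mean of $\omega^g\prod_{i\in J}f_i$ over $\cB$ is negligible, uniformly in $g$ and the $f_i$.
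\end{prop}

\begin{proof}
Apply the Cauchy--Schwarz inequality once for each $i\in J$. The absolute value of the mean, raised to the power $2^{\#J}$, is at most the mean of $\omega^{\square g}$ over pairs $(p_i,p_i')\in X_i^2$, $i\in J$. Here $\square g$ is the alternating sum of $g$ over the vertices of the cube. This mean is non-negative, and there are $\ell^{O(1)}$ leading terms. It therefore suffices to show that its expectation is negligible when the choices are made at random.

Independently for each split rational prime, choose a place above it by Haar measure, and label first the prime of $K$ below this place. Then choose the $\lambda_i$ independently by Haar measure among all lifts.

Cubes with some $p_i=p_i'$ are negligible. Fix the middle primes of a cube and the places above them. Put
$$A=\F_3[t_i:i\in I]/(t_i^2),\qquad\Psi=\prod_{i\in I}\bigl(1+t_i(\kappa_{p_i}-\kappa_{p_i'})\bigr):G\to A^\times,$$
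and let $\tp:A\to\F_3$ be the coefficient of $\prod_{i\in I}t_i$. Let $\p$ be the first prime above $p$, and define a cocycle $c_1:F\to A(\Psi)$ as follows. In case (A) it takes the values $C_{\p\q}$ at $x_\q$ and $-C_{\p\q}$ at $x_{\q'}$. In case (B) it takes the values $C_\p$ at $x_o$, $d_{\p\rr}t_i$ at $x_\rr$ and $-d_{\p\rr}t_i$ at $x_{\rr'}$. It vanishes on the other generators. Define $c_2$ in the same way using $\bar\p$. Neither cocycle depends on $p$, and
$$\square g=\Theta(p)-\Theta(p'),\qquad\Theta(p)=\tp c_1(\lambda_\p)+\tp c_2(\lambda_{\bar\p}).$$
The random variables $\Theta(p)$ are independent for distinct $p$. So we must show that the expectation of $\omega^{\Theta(p)}$, with $p$ also random, is negligible.

The maps $\Psi$, $c_1$ and $c_2$ factor through a quotient of $F$ of bounded order. Dividing it by the image of $\cN$ gives a quotient of $G$ ramified only at $3$ and at the middle primes of the cube. By Lemma \ref{cheb}, we may therefore replace $(\lambda_\p,\lambda_{\bar\p})$ by independent Haar-random lifts $(\lambda,\lambda')$ of $(\sigma,\iota\sigma\iota)$. Here $\sigma\in G_K$ is Haar-random, subject to the condition on $\sigma|_{\mathsf M}$ which defines $\cP$.

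Modulo the $t_i$, the $c_j$ are homomorphisms $\bar c_j:G\to\F_3$. The sign conditions in (A) and (B) say that $\bar c_2(\iota\sigma\iota)=(-1)^m\bar c_1(\sigma)$. Choose a generator $s$, either some $x_\q$ or $x_o$, with $\bar c_1(s)\neq0$; then $\Psi(s)=1$. Let $s_1,\ldots,s_m$ be generators $x_\rr$, one above each unprimed $p_i$ with $i\in I$, and put
$$y=[s_1,[s_2,\ldots,[s_m,s]\ldots]].$$
Let $y'$ be the same commutator formed from lifts of the $\iota$-conjugates of the images of these generators. If $\Psi(v)=1$, any cocycle satisfies $c([v',v])=(\Psi(v')-1)c(v)$. Conjugation by $\iota$ changes the sign of each $\kappa_{p_i}$. Hence
$$\tp c_1(y)=\bar c_1(s),\qquad\tp c_2(y')=(-1)^m\bar c_2(\iota s\iota)=\bar c_1(s).$$

The field $\mathsf M$ is unramified at the primes of $\cP$, so the image of $y$ in $G$ comes from $G_{\mathsf M}$. Thus $(\lambda,\lambda')\mapsto(y\lambda,y'\lambda')$ preserves our measure. It adds the non-zero constant $2\bar c_1(s)$ to $\Theta$, so the expectation of $\omega^\Theta$ is zero.
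\end{proof}

\section{Cubic Twists.}

Make the choices of Proposition \ref{key}, and fix a class which is not discarded in Proposition \ref{redei}. Fix a basis of $R^{n+1}$ whose last vectors lift a basis of $V_1$. In this basis $H$ has an invertible upper left block $H_0$. Let $H_1$ be the Schur complement. It is Hermitian and divisible by $\varpi$, and $\det H$ is a constant times $\det H_0\det H_1$. The forms $\langle\ ,\ \rangle_m$ may be computed from $H_1$ in place of $H$.

Let $J$ be a set of $m+1$ or $m+2$ indices, not containing the index below $*$. Each measure $\nu$ which enters $M(D)$, $T(D)$ or $\theta(u)$ depends on a set $E_\nu$ of indices. Apart from the index below $*$, this set has at most two elements. We have
\begin{equation}\label{expand}
\theta(\nu)=\sum_I\varpi^{\#I}\int\rho\chi_{D_0}\prod_{i\in I}\frac{\chi_{p_i}-1}{\varpi}\ d\nu ,
\end{equation}
and the term indexed by $I$ depends only on the primes at $E_\nu\cup I$.

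\begin{defn}
Two elements of the class lie in the same $J$-cell if, for all these measures, the terms of \eqref{expand} with $\#I\leqslant m$ and $J\not\subset E_\nu\cup I$ agree modulo $\varpi^{m+1}$.
\end{defn}

There are $\exp(\ell^{O(1)})$ cells.

\begin{lem}\label{cell}
If $g$ is a leading term on the indices $J$, then the sum of $\omega^g$ over a $J$-cell is $\#\cB$ times a negligible quantity.
\end{lem}

\begin{proof}
If $\#J\geqslant3$, each condition defining the class or the cell omits an index of $J$, so Proposition \ref{key} applies. If $\#J=2$, then $m=1$ and $g$ has shape (B). The class also prescribes the symbols between the two indices. By cubic reciprocity these are the values $\mu(\p,\rr;\varnothing)$. Detecting them by characters only changes the coefficients $d_{\p\rr}$.
\end{proof}

Fix $D'$ in a cell, and write $\Delta f=f(D)-f(D')$ for $D$ in the same cell. Put $m'=\#J-2$. By \eqref{expand} and Proposition \ref{herm}, we have modulo $\varpi^{m'+1}$
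\begin{equation}\label{var}
\Delta T\equiv0,\qquad\Delta\theta(u)\equiv0,\qquad\Delta H\equiv\Delta M\equiv\varpi^{m'}\Xi .
\end{equation}
Here $\Xi_{\p\q}=\Delta\mu(\p,\q;J\setminus\{i,i'\})$ if $\p$ and $\q$ lie above distinct indices $i,i'\in J$, and all other entries of $\Xi$ are zero. As $H$ is Hermitian, $\Xi$ is $(-1)^{m'}$-symmetric. If $m'=0$ then $\Xi=0$, because the class is fixed. If $\#J=m+1$, the column $o$ satisfies, modulo $\varpi^{m+1}$,
\begin{equation}\label{var0}
\Delta M_{jo}\equiv\begin{cases}\varpi^m\Delta\mu(j,o;J\setminus\{i\})&\text{if $j$ lies above $i\in J$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

A tensor $C\in V_1\otimes V_1$ is \emph{admissible of level $m$} if it is $(-1)^m$-symmetric and $\bar C=(-1)^{m+1}C$. The admissible tensors in $V_m\otimes V_m$ form the dual of the space of forms allowed by Lemma \ref{conj}. We view $C$ as a matrix, with one block for each pair of indices.

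\begin{defn}
Let $J$ consist of one split top index and some middle indices, none below $*$. It is adapted to $C$ in each of the following cases.
\begin{enumerate}
\item[(a)] $\#J=m+2$, exactly one unordered pair of distinct indices of $J$ has a non-zero block, and this pair contains the top index.
\item[(b)] $m=1$, $V_1=V_1^+$, $J=\{i,i',i''\}$, and $C_{ii'}+C_{i'i''}+C_{i''i}\neq0$.
\item[(c)] $\#J=m+1$, the middle indices of $J$ lie in an isolated set, and $C=\omega\otimes y+(-1)^my\otimes\omega$, where $\bar y=(-1)^my$ and $y$ is non-zero above the top index.
\end{enumerate}
\end{defn}

\begin{lem}\label{exist}
Let $C\neq0$ be admissible of level $m\leqslant m_0$. An adapted set exists in families (I) and (II). In family (III), one exists if $m=1$, or if $C\in V\otimes V$ with $V$ spread.
\end{lem}

\begin{proof}
Suppose that $C\in V\otimes V$ with $V$ spread. If $C$ remains non-zero modulo $\omega$, then it has a non-zero block between a middle index and a split top index. Adding $m$ indices of $I_0$ gives (a). Otherwise, since $\omega\otimes\omega$ is not admissible of any level, $C$ has the shape in (c) with $y\notin\langle\omega\rangle$.

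In family (III) with $m=1$, fix a split top index $i''$. If the sum in (b) vanished for all middle $i,i'\neq1$, then $C_{ii'}$ would have the form $f(i)-f(i')$ on these indices. This contradicts Proposition \ref{redei}(ii).
\end{proof}

\begin{prop}\label{digit}
Let $J$ be adapted to an admissible tensor $C$ of level $m$. On each $J$-cell the following hold.
\begin{enumerate}
\item[(i)] $H_1$ is constant modulo $\varpi^m$, and $\varpi^{-m}\tr(C\,\Delta H_1)\equiv\Delta g\bmod\varpi$ for a leading term $g$ on the indices $J$.
\item[(ii)] Suppose that $V_e\neq0=V_{e+1}$, that $C$ is the inverse of $\langle\ ,\ \rangle_e$, and that $m=e+2j$ with $j\geqslant1$. Then for a leading term $g'$ on the indices $J$,
$$\cU(D)/\cU(D')\equiv1+(-3)^j\Delta g'\pmod{3^{j+1}}.$$
\end{enumerate}
\end{prop}

\begin{proof}
(i) Modify the last basis vectors by multiples of $\varpi$ so that $H(D')$ is block diagonal. This does not change any Schur complement. Let $Y$ be the matrix of these vectors, and let $Z$ be the upper part of $\Delta H\,Y$ in the new basis. Then
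\begin{equation}\label{schur}
\Delta H_1=Y^*\Delta H\,Y-Z^*H_0(D)^{-1}Z .
\end{equation}

In cases (a) and (b) we have $m'=m$. So \eqref{var} gives $\Delta H_1\equiv0\bmod\varpi^m$ and $\varpi^{-m}\tr(C\Delta H_1)\equiv\tr(C\Xi)$. In case (a), the two non-zero blocks contribute equally, because $C$ and $\Xi$ are both $(-1)^m$-symmetric. Hence $\tr(C\Xi)=\Delta g$ with $g$ of shape (A).

In case (b), let $\Xi_{ii'}$ be the sum of the entries in a block of $\Xi$. Every $\row_\p$ kills the cocycle $(\theta-1)/\varpi$, whose coordinates are constant on the cell and are $\equiv1$ at the large primes. So the antisymmetric $3\times3$ matrix $(\Xi_{ii'})$ has zero row sums, and $\Xi_{ii'}=\Xi_{i'i''}=\Xi_{i''i}$. Thus $\tr(C\Xi)$ is a non-zero multiple of an entry in the row of the top index. It is again $\Delta g$ with $g$ of shape (A).

In case (c) we have $m'=m-1$. Let $I$ be the set of middle indices of $J$. Every non-zero entry of $\Xi$ has its row or column above $I$, where $V_1$ vanishes. So the first term of \eqref{schur} is divisible by $\varpi^m$. The second is divisible by $\varpi^{\max(2,2m-2)}$. Hence $H_1$ is constant modulo $\varpi^m$.

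Let $c$ be a fixed combination of the columns of $Y$ which lifts $\omega$. It is the $o$-th unit vector plus $\varpi c^{(1)}$, for some $c^{(1)}$. Since $M(D')c\equiv0\bmod\varpi$, it follows from \eqref{var} and \eqref{var0} that
$$\Delta H\,c\equiv T\,\Delta M\,c\pmod{\varpi^{m+1}},\qquad\Delta M\,c\equiv0\pmod{\varpi^m}.$$
So the second term of \eqref{schur} does not contribute to the $(y,\omega)$ entry modulo $\varpi^{m+1}$. This entry is $\varpi^m$ times
$$\sum_{\p\mid p}y_\p\Bigl(\Delta\mu(\p,o;I)+\sum_{i\in I}\sum_{\rr\mid p_i}c^{(1)}_\rr\,\Delta\mu(\p,\rr;I\setminus\{i\})\Bigr),$$
where $p$ is the top prime of $J$. As $\Delta H_1$ is Hermitian, $\tr(C\Delta H_1)$ is $\pm2$ times this entry. This gives $g$ of shape (B).

(ii) The largest elementary divisor of $H_1$ is $\varpi^e$, and $\varpi^eH_1^{-1}\equiv C\bmod\varpi$. By (i),
$$\det H_1(D)/\det H_1(D')\equiv1+\varpi^{2j}\Delta g\pmod{\varpi^{2j+1}}.$$
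Note that $2j+1\leqslant m$. The factors $\det T$, $\theta(u)$, $D^{1/3}$ and $\mathrm{rad}(D)$ are constant modulo $\varpi^m$ on the cell. The factor $\det H_0$ is constant modulo $\varpi^{m'}$, and $m'\geqslant2j+1$ unless we are in case (c) with $e=1$.

In that remaining case,
$$\det H_0(D)/\det H_0(D')\equiv1+\varpi^{2j}\tr(H^-\Xi)\pmod{\varpi^{2j+1}},$$
where $H^-$ is the partial inverse of $H\bmod\varpi$ given by $H_0^{-1}$. A unit vector above $I$ is orthogonal to $V_1$, so it lies in the image of $H\bmod\varpi$. As $I$ lies in an isolated set, $H^-$ therefore vanishes above $I\times I$. By the symmetry of $\Xi$, the trace is then a combination of the $\Delta\mu(\p,\rr;I\setminus\{i\})$. This only changes the coefficients $d_{\p\rr}$ of $g$.

Proposition \ref{det} now gives the required congruence modulo $\varpi^{2j+1}$, up to a sixth root of unity. Both sides lie in $1+3R$ by Lemma \ref{bsd}, so this root of unity is $1$. Since both sides lie in $\Z_3$, the congruence holds modulo $3^{j+1}$.
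\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
In each of the families (I), (II) and (III), the law of $\cS(D)$ for $D\in\cD(X)$ converges in $\Z_3$ to the corresponding measure $\mu$.
\end{thm}

\begin{proof}
\emph{The forms.} Let $m\leqslant m_0$. Consider the elements of a class on which the forms of levels less than $m$ take prescribed values. Let $C\neq0$ be an admissible tensor in $V_m\otimes V_m$ which has an adapted set $J$. By Proposition \ref{digit}(i), these elements form a union of $J$-cells. On each cell, the value of $C$ on $\langle\ ,\ \rangle_m$ is a constant plus a leading term. By Lemma \ref{cell}, the corresponding character sum is negligible. There are only $\exp(\ell^{O(1)})$ classes, forms, tensors and cells. So wherever adapted sets exist for all $C$, the form $\langle\ ,\ \rangle_m$ is conditionally uniform among the forms allowed by Lemma \ref{conj}, with a negligible total error.

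In families (I) and (II), Lemma \ref{exist} gives this for all $m\leqslant m_0$. In family (III) it gives it for $m=1$. There, given the types and the rank, the law of $(V_1,\langle\ ,\ \rangle_1)$ is therefore asymptotically invariant under $\mathrm{GL}(Z^+)$. The dimension of $V_2$ is bounded in probability. As at the end of the proof of Proposition \ref{redei}, $V_2$ is almost always spread, and the levels $m\geqslant2$ follow. The same invariance shows that, when $V_2=0$, any bounded number of entries above the diagonal of the inverse of $\langle\ ,\ \rangle_1$ are asymptotically independent and uniform, outside the excluded indices. So this inverse almost always has adapted sets of type (a) at all odd levels up to $m_0$.

\emph{The valuation.} Put $(a_m,c_m)=(\dim V_m^+,\dim V_m^-)$ in families (I) and (II), and $(a_m,c_m)=(0,\dim V_m)$ in family (III). As $m_0$ is arbitrary, this sequence follows in the limit the Markov chain of Lemma \ref{model}, with the initial laws found there. In particular it reaches $(0,0)$ for almost all $D$, and then $\cL(D)\neq0$ by Proposition \ref{det}. We have $c_1-a_1=|r(D)-2|$ and $c_{2i+1}-a_{2i+1}=c_{2i}-a_{2i}$. Lemmas \ref{bsd} and \ref{sel} and \eqref{length} give
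$$\ord_3\cL(D)=\tfrac12\bigl(n+|r(D)-2|\bigr)+a_1+c_2+a_3+c_4+\cdots .$$
The first term is $k(D)+1$ if $r(D)=0$, and $k(D)-1$ otherwise. By Lemma \ref{model}, $\ord_3\cS(D)$ has the required law.

\emph{The unit part.} Fix a sequence $(a_m,c_m)$ whose last non-zero term has index $e$; always $e\geqslant1$. Fix a character of $1+3\Z_3$ of conductor $3^{j+1}$, with $j\geqslant1$, and take $m=e+2j\leqslant m_0$. Prescribe the class and the forms up to level $e$. The inverse $C$ of the last form is admissible of level $m$, and we have seen that it almost always has an adapted set $J$. The elements in question form a union of $J$-cells. By Proposition \ref{digit}(ii), on each cell our character takes $\cU(D)$ to a constant times $\omega^{\pm g'}$. By Lemma \ref{cell}, its sum over all $D\in\cB^\circ$ with the given sequence is $o(\#\cB)$.

Thus $\cU(D)$ is asymptotically uniform in $1+3\Z_3$ and independent of the valuation. The same holds for $\mu$, and the theorem follows.
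\end{proof}

The corollary in the introduction follows from Theorem \ref{main} and Lemmas \ref{bsd} and \ref{model}. For the last claim in (iii), note that equidistribution forces each value of $\cU(D)$ to have relative density zero.

\begin{remark}
The $m$-th digit is handled using at most $m+2$ prime factors of $D$, so the proof needs $k(D)\to\infty$. It does not give the distribution for prime $D$. We also do not treat the $2$-adic analogue for the quadratic twists of \cite{Ke1}; we divided by $2$ in Propositions \ref{herm}, \ref{key} and \ref{digit}.
\end{remark}

\appendix
\section{}

\begin{lem}\label{model}
Consider the following Markov chain on pairs of non-negative integers of equal parity. For odd $m$, $a_{m+1}$ and $c_{m+1}$ are the nullities of independent uniform alternating matrices over $\F_3$ of sizes $a_m$ and $c_m$. For even $m$, they are the two nullities of a uniform $a_m\times c_m$ matrix. Start the chain with $c_1=a_1+2$ and $a_1$ as in Proposition \ref{redei}(i), or with $a_1=0$ and $c_1\to\infty$.

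The chain reaches $(0,0)$ almost surely, and the corresponding measure $\mu$ exists. Under $\mu$, the valuation has the law of $a_1+c_2+a_3+\cdots$. The unit part is independent of it and uniform in $1+3\Z_3$. Every even valuation has positive mass, and the mass of $\Z_3^\times$ is the product in the corollary.
\end{lem}

\begin{proof}
Write $\mathsf N(a,g)=\left(\begin{smallmatrix}3A&B\\-B^t&C\end{smallmatrix}\right)$, and let $(a_1,c_1)$ be the nullities of $B\bmod 3$. Pivot on the invertible part of $B$. This leaves a Haar-random matrix $\left(\begin{smallmatrix}3A_1&3B_1\\-3B_1^t&C_1\end{smallmatrix}\right)$ with block sizes $a_1,c_1$. Now pivot on the invertible parts of $C_1$ and then of $A_1$. This leaves $3$ times a Haar-random matrix of the original shape, with block sizes $a_2,c_2$. Including this factor $3$, the valuation removed from the Pfaffian is $(a_1+c_2)/2$. Iterating gives the chain.

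For $\mathsf N(a,0)$, first move one index from the first block to the second. Then $B\bmod 3$ consists of a zero column and a uniform $(a-1)\times a$ matrix, which gives the initial law in family (I).

The nullities of large uniform matrices of these shapes have limiting laws. The chain is non-increasing and can leave every state other than $(0,0)$, so it is absorbed. Scaling a row and the corresponding column by a unit proves the claim about unit parts. The paths which pass through $(0,2)$ and remain there for various times give all even valuations. The valuation is zero precisely when $a_1=c_2=0$, and the usual formulas for the probability of full rank give the three products.
\end{proof}

\begin{lem}\label{boxes}
All but $o(\#\cD(X))$ elements of $\cD(X)$ lie in regular boxes contained in $[1,X]$. These boxes are disjoint and have total size $O(\#\cD(X))$.
\end{lem}

\begin{proof}
Let $\alpha$ be the density of $\cP$. Let $N(X)$ be the number of all cube-free $D\leqslant X$ composed of primes of $\cP$. The Selberg--Delange method \cite[II.5]{Te} gives $N(X)\sim cX(\log X)^{\alpha-1}$. Twisting by the cubic characters modulo $9$ and by $(-1)^{r(D)}$ shows that $\#\cD(X)\gg N(X)$.

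The asymptotic formula also gives the proportion of these $D$ divisible by $p$ or by $pq$, uniformly for distinct $p,q\leqslant X^{1/\ell}$ in $\cP$. It is $(1+o(1))f(p)$ or $(1+o(1))f(p)f(q)$, where $f(p)=p^{-1}+O(p^{-2})$. On average, $D$ has $O(\log\ell)$ prime factors exceeding $X^{1/\ell}$. Tur\'an's variance argument and Mertens' theorem now give conditions (1)--(3) for almost all $D$.

Next consider the $D$ divisible by $pq$, where $p$ and $q$, possibly equal, lie in the same large interval. Those with $p\leqslant X^{1/5}$ number $\ll N(X)\sum_{p\text{ large}}(p\log p)^{-1}=o(N(X))$. The others number $\ll X/\log X=o(N(X))$. Finally, almost all $D$ satisfy $D(1+\ell^{-2})^{2\ell}\leqslant X$.
\end{proof}

\begin{lem}\label{cheb}
Let $\mathsf M'/\Q$ be a Galois extension of bounded degree which is a $3$-extension of $\mathsf M$. Suppose that $\mathsf M'/\mathsf M$ is ramified only at $3D_0$ and at boundedly many middle primes. For a top index $i$, the Frobenius classes of the primes of $X_i$ are equidistributed, with negligible error, among those allowed by the conditions in $\mathsf M$.
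\end{lem}

\begin{proof}
Let $d$ be the absolute discriminant of $\mathsf M'$. For $x\geqslant d^{O(1)}$, \cite[Theorem 1.1]{TZ} gives the Chebotarev asymptotic, including the term from a possible exceptional zero, with relative error
$$O\bigl(e^{-c\log x/\log d}+e^{-c\sqrt{\log x}}\bigr).$$
In a top interval $\log x/\log d\gg e^{\sqrt\ell}$, so this error is negligible, even relative to the length of the interval. By \cite[Theorem 3]{St}, an exceptional zero comes from a quadratic subfield. Such a field lies in the fixed field $\mathsf M$, so its contribution is negligible too.
\end{proof}

\begin{lem}\label{sieve}
Let $i\neq j$, with $X_i$ split. For $p\in X_i$ and $q\in X_j$, put $s(p,q)=(q/\pi_\p)_3^{\pm1}$ if $X_j$ is inert. If $X_j$ is split, put $s(p,q)=(\pi_\p/\pi_\q)_3^{a}(\pi_\p/\pi_{\bar\q})_3^{b}$, with $(a,b)\not\equiv(0,0)\bmod3$. Then the mean of $f(p)f'(q)s(p,q)$ is negligible for all $f,f'$ bounded by $1$.
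\end{lem}

\begin{proof}
Let $P$ be the right end of the larger interval, and let $X'$ be the set of smaller primes. By cubic reciprocity, $s$ is a primitive residue character of $\Z$ or $\Z[\omega]$ evaluated at the larger prime, or at its generator. The modulus has norm at most $P^2$, and distinct elements of $X'$ give distinct characters.

Apply the large sieve inequality for $\Z$ or $\Z[\omega]$ \cite{Hu},
$$\sum_{\mathrm N\mathfrak f\leqslant Q}\ \sum_{\chi\text{ primitive mod }\mathfrak f}\Bigl|\sum_{\mathrm Nx\leqslant Y}b_x\chi(x)\Bigr|^2\ll(Q^2+Y)\sum|b_x|^2,$$
to the fourth power of the sum over the larger prime, with $Q=P^2$ and $Y=P^4$. The eighth powers of the absolute values of these sums add up to $O(P^8)$. By H\"older's inequality, the mean is $O(\ell^2\log X\cdot(\#X')^{-1/8})$. This is negligible, because $\log\#X'\gg\exp\ell^{1/3}$.
\end{proof}

\end{document}
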